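\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ee}{\mathsf e}
\newcommand{\ii}{\mathsf i}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The paramagnetic inequality]{The paramagnetic inequality for the Pauli operator in an arbitrary magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state energy of the Pauli operator $D_A^2+V$ on $\RR^n$, $n\geq 2$. The paramagnetic conjecture of Hogreve, Schrader and Seiler asserts that a magnetic field never raises this energy. Avron and Simon showed that it fails for some potentials. We determine the potentials for which it is true. Assuming that $V$ stays above the field-free ground state energy at infinity, we prove that the inequality holds for all magnetic fields if and only if the logarithm of the field-free ground state is superharmonic on every two-dimensional plane. In particular, every nonzero magnetic field strictly lowers the ground state energy of the hydrogen atom. The inequality holds for confining convex potentials and in bounded convex domains, and it fails for the hydrogen molecular ion with distant nuclei. We also prove it for the first min-max level of the Dirac--Coulomb operator.
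\end{abstract}


\maketitle

\section{Introduction}

\subsection{The setting}
Fix $n\geq 2$ and Hermitian $N\times N$ matrices $\gamma_1,\ldots,\gamma_n$ such that $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$. A real one-form $A=\sum_j A_j\,dx_j$ on $\RR^n$ will be called \emph{admissible} if its coefficients belong to $L^p_{\loc}$ for some $p>n$. No condition is imposed at infinity. The magnetic field is $dA$, and the magnetic Dirac operator is
\[
D_A=\sum_{j=1}^n\gamma_j(-i\partial_j-A_j).
\]
Let $V\in L^q_{\loc}(\RR^n)$, $q>n/2$, be real and bounded below outside some ball. We may and do take $q<n$. The ground state energy of the Pauli operator $D_A^2+V$ is
\begin{equation}\label{e:E}
E(A,V)=\inf\Big\{\|D_Au\|^2+\int V|u|^2dx\ :\ u\in C_c^\infty(\RR^n,\CC^N),\ \|u\|=1\Big\}.
\end{equation}
For $n=3$, the Pauli matrices $\gamma_j=\sigma_j$ and a smooth $A$, this operator is
\[
(-i\nabla-A)^2-\sigma\cdot\operatorname{curl}A+V .
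\]
The number $E(A,V)$ does not depend on the choice of $N$ and $\gamma_j$. Indeed, every system $(\gamma_j)$ is an orthogonal sum of irreducible ones, and an irreducible system is unique up to unitary equivalence and an overall sign.

The field-free energy $E_0=E(0,V)$ is the bottom of the spectrum of the Schr\"odinger operator $H=-\Delta+V$. Our standing assumption is that there are $R_0,\kappa>0$ such that
\begin{equation}\label{e:gap}
V(x)\geq E_0+\kappa^2\quad\text{for almost all } x \text{ with } |x|>R_0 .
\end{equation}
This covers confining potentials, as well as potentials that vanish at infinity and have a negative eigenvalue. Under \eqref{e:gap}, $E_0$ is a simple isolated eigenvalue of $H$. Its normalized eigenfunction $\varphi$ can be chosen continuous and strictly positive, see \cite{Si82}, and $\varphi\in W^{2,q}_{\loc}$ by elliptic regularity. We write
\[
\varphi=e^{-f}.
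\]
Then $f\in W^{2,q}_{\loc}$, $\nabla f\in L^p_{\loc}$ for some $p>n$, and
\begin{equation}\label{e:riccati}
|\nabla f|^2-\Delta f=V-E_0 .
\end{equation}

A real symmetric matrix is called \emph{$2$-nonnegative} if the sum of its two smallest eigenvalues is nonnegative. Equivalently, its trace over every two-dimensional subspace is nonnegative. The function $f$ is \emph{$2$-convex} if its Hessian $\nabla^2f$ is $2$-nonnegative almost everywhere, and \emph{strictly $2$-convex} if the above sum is positive almost everywhere. Convex functions are $2$-convex and $2$-convex functions are subharmonic. For $n=2$, $2$-convexity is the same as subharmonicity.

\subsection{Main results}
Hogreve, Schrader and Seiler \cite{HSS78} conjectured that the \emph{paramagnetic inequality}
\begin{equation}\label{e:para}
E(A,V)\leq E(0,V)
\end{equation}
holds for all $A$ and $V$. Avron and Simon \cite{AvSi79} gave a counterexample. Our first theorem identifies the potentials for which the conjecture is correct.

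\begin{theorem}\label{t:main}
Suppose that $V$ satisfies \eqref{e:gap}. The following are equivalent:
\begin{enumerate}
\item[(i)] inequality \eqref{e:para} holds for every admissible $A$;
\item[(ii)] inequality \eqref{e:para} holds for every smooth compactly supported $A$;
\item[(iii)] the function $f=-\log\varphi$ is $2$-convex.
\end{enumerate}
If $f$ is strictly $2$-convex, then \eqref{e:para} is strict whenever $dA\neq0$.
\end{theorem}

The criterion is easy to test in the standard examples.

\begin{cor}\label{c:examples}
\begin{enumerate}
\item[(a)] Let $n=3$ and $Z>0$. For every admissible $A$,
\[
E(A,-Z/|x|)\leq -Z^2/4 ,
\]
with equality if and only if $dA=0$.
\item[(b)] If $V$ is convex and tends to $+\infty$ at infinity, then \eqref{e:para} holds for every admissible $A$.
\item[(c)] Let $\Omega\subset\RR^n$ be a bounded convex domain with first Dirichlet eigenvalue $\lambda_1(\Omega)$, and let $A\in L^p(\Omega)$, $p>n$. Then
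\[
\inf\big\{\|D_Au\|^2 : u\in C^\infty_c(\Omega,\CC^N),\ \|u\|=1\big\}\leq\lambda_1(\Omega).
\]
\item[(d)] Let $V$ satisfy \eqref{e:gap}. If $V$ is even, is continuous near the origin and $V(0)>E_0$, then \eqref{e:para} fails for some $A\in C_c^\infty$. This applies to $V=-|x-a|^{-1}-|x+a|^{-1}$ on $\RR^3$ when $|a|\geq 8$.
\end{enumerate}
\end{cor}

Our second theorem concerns an energy level in a spectral gap. Let $n=3$ and $0<\nu<1$, and consider the Dirac--Coulomb operator $\alpha\cdot(-i\nabla-A)+\beta-\nu/|x|$. Eliminating the lower components of the spinor leads to the quadratic forms
\[
J^A_\lambda(u)=\int\Big(\frac{|D_Au|^2}{1+\lambda+\nu/|x|}+\Big(1-\lambda-\frac{\nu}{|x|}\Big)|u|^2\Big)dx,\qquad \lambda>-1,
\]
which decrease in $\lambda$. The first min-max level is
\[
\lambda_\nu(A)=\inf\big\{\lambda>-1 : J_\lambda^A(u)<0\ \text{for some } u\in C_c^\infty(\RR^3,\CC^2)\big\}.
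\]
For $A=0$ it is the lowest eigenvalue in the gap $(-1,1)$, namely $\sqrt{1-\nu^2}$; see \cite{DES00}. For homogeneous fields it is studied in \cite{DEL07}, where it describes the ground state until it reaches the lower edge of the gap.

\begin{theorem}\label{t:dirac}
For every $\nu\in(0,1)$ and every admissible $A$ on $\RR^3$, we have
\[
\lambda_\nu(A)\leq\sqrt{1-\nu^2}.
\]
\end{theorem}

\subsection{Discussion}
For a particle without spin, the diamagnetic inequality says that a magnetic field can only raise the ground state energy. The paramagnetic conjecture says that the Zeeman term of the electron always compensates for this increase. Lieb proved \eqref{e:para} for homogeneous fields, and Avron and Seiler \cite{AvSe79} proved it for a special class of inhomogeneous ones. The counterexample in \cite{AvSi79} is based on the Aharonov--Bohm effect. For later work on inhomogeneous fields and for the history of the problem, including Lieb's theorem, we refer to Erd\H os \cite{Er97,Er07}.

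These positive results allow general potentials and restrict the field. They leave open the complementary question: for which potentials is \eqref{e:para} true in every field? To our knowledge the answer was not known even for the Coulomb potential or the harmonic oscillator. Theorem \ref{t:main} answers the question in the class \eqref{e:gap}. Corollary \ref{c:examples}(d) shows that the failure found by Avron and Simon already occurs in a symmetric double well whose central barrier exceeds the ground state energy.

The analytic scheme of our proof comes from Kordyukov's paper \cite{Ko24} on the Bochner--Schr\"odinger operator. There, a single lower bound for $\|(H_p-\lambda)u\|$, valid for sections supported outside a compact set, is used twice. It shows that the spectrum in a gap is discrete, and, combined with exponential weights, it localizes the eigensections near the compact set. We apply this scheme to the de Rham operator coupled to $A$ and deformed by the weight $\varphi$. On forms of even degree, this operator satisfies such a lower bound \emph{with a constant independent of $A$}. For compactly supported $A$, the first use of the bound gives a Fredholm operator of positive index, hence a zero mode. The second use localizes the zero mode uniformly in $A$, which allows us to pass to arbitrary fields. The zero mode is the trial state for \eqref{e:para}.

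Several other ideas are borrowed. The deformation is Witten's \cite{Wi82}, and the deformed operator is of Callias type \cite{Ca78}. The use of an index to bound Dirac eigenvalues uniformly in the gauge field is due to Vafa and Witten \cite{VW84}. Sharp estimates of this kind on the sphere are given in \cite{He05}, and Dirac operators with potentials yield sharp inequalities in scalar curvature geometry, see for instance \cite{WXY24}. Our proof of necessity compares Witten Laplacians in different degrees, in the spirit of Helffer and Sj\"ostrand \cite{HS94}.

Corollary \ref{c:examples}(b) also implies that $0$ belongs to the essential spectrum of $D_A$ for every admissible $A$ (see Section \ref{s:examples}). Thus $D_A$ never has compact resolvent. For $n=2,3$, Helffer, Nourrigat and Wang \cite{HNW89} obtained this under conditions on the derivatives of the field. For smooth $A$, this qualitative statement can also be deduced from coarse index theory, cf. \cite{Roe16}, so we claim novelty only for the sharp inequalities behind it.

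Sections \ref{s:suff} and \ref{s:nec} contain the two directions of Theorem \ref{t:main}. Corollary \ref{c:examples} is derived in Section \ref{s:examples}, and Theorem \ref{t:dirac} in Section \ref{s:dirac}.

\section{Sufficiency of $2$-convexity}\label{s:suff}

Here we prove the implication (iii)$\Rightarrow$(i) of Theorem \ref{t:main} and the statement on strictness.

We write $\langle\cdot,\cdot\rangle$ for pointwise inner products and $(\cdot,\cdot)$ for the $L^2$ inner product. The ball of radius $r$ about the origin is $B_r$, and $H^1_c$ consists of the elements of $H^1$ with compact support. We fix $\chi\in C_c^\infty(\RR^n)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$, and put $\chi_R(x)=\chi(x/R)$.

By the H\"older inequality and the Rellich theorem, multiplication by a compactly supported function in $L^p$, $p>n$, is a compact operator from $H^1$ to $L^2$. Locally, this applies to $A$, $\nabla f$, $|V|^{1/2}$ and $|\nabla^2f|^{1/2}$. In particular, the quadratic forms below extend by continuity from $C_c^\infty$ to $H^1_c$, and trial functions in \eqref{e:E} may be taken from $H^1_c$.

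\subsection{A lower bound independent of the field}
Let $\Lambda=\bigoplus_k\Lambda^k$ be the exterior algebra of $\CC^n$. Denote by $\ee_j$ the exterior multiplication by $dx_j$ and by $\ii_j$ its adjoint, and put
\[
c_j=\ee_j-\ii_j,\qquad \hat c_j=\ee_j+\ii_j .
\]
For a real vector $v$, we write $c(v)=\sum v_jc_j$, and similarly $\hat c(v)$ and $\ii(v)$. Then $c(v)$ is skew-adjoint, $\hat c(v)$ is self-adjoint, $-c(v)^2=\hat c(v)^2=|v|^2$, and $c(v)$ anticommutes with $\hat c(v')$ for all $v,v'$. The operator
\[
\cD_A=\sum_j c_j(\partial_j-iA_j)
\]
on differential forms is the operator $D_A$ for the choice $\gamma_j=ic_j$. It can therefore be used in \eqref{e:E}.

For a real symmetric matrix $S$, let $\widehat S=\sum_{j,k}S_{jk}\ee_j\ii_k$ be its extension to $\Lambda$ as a derivation. It preserves the degree and vanishes on $\Lambda^0$. Its eigenvalues on $\Lambda^k$ are the sums of $k$ eigenvalues of $S$ with distinct indices. If $S$ is $2$-nonnegative, then all its eigenvalues except possibly the smallest are nonnegative. Hence
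\begin{equation}\label{e:Spos}
S\ \text{is $2$-nonnegative}\quad\Longrightarrow\quad \widehat S\geq0\ \text{on}\ \Lambda^k\ \text{for all}\ k\neq1 .
\end{equation}
In the same way, $\widehat S>0$ on $\Lambda^k$ for $k\geq2$ if the two smallest eigenvalues of $S$ have a positive sum.

We introduce the deformed operator
\[
Q_A=\cD_A+\hat c(\nabla f).
\]
It exchanges forms of even and odd degree. For $A=0$,
\[
Q_0=d_f+d_f^*,\qquad d_f=\varphi\, d\,\varphi^{-1},\qquad d_f^*=\varphi^{-1}d^*\varphi ,
\]
so that $Q_0\varphi=0$. For a real Lipschitz function $g$, we have
\begin{equation}\label{e:comm}
Q_A(g\Psi)=gQ_A\Psi+c(\nabla g)\Psi,\qquad |c(\nabla g)\Psi|=|\nabla g|\,|\Psi| .
\end{equation}

The next identity is stated with a weight, which will be needed in Section \ref{s:dirac}.

\begin{lemma}\label{l:identity}
Let $w\geq0$ be bounded and measurable. Suppose that the vector field $Y=w\nabla f$ belongs to $W^{1,q}_{\loc}$ and that its Jacobian matrix $S=(\partial_jY_k)$ is symmetric. Then, for every admissible $A$ and every $\Psi\in H^1_c(\RR^n,\Lambda)$,
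\[
\int w|Q_A\Psi|^2=\int w|\cD_A\Psi|^2+\int\big(w|\nabla f|^2-\Div Y\big)|\Psi|^2+2\int\langle\widehat S\Psi,\Psi\rangle .
\]
\end{lemma}

\begin{proof}
It suffices to consider $\Psi\in C_c^\infty$. When we expand the square, the cross term is $2\re(\cD_A\Psi,\hat c(Y)\Psi)$. The Hermitian matrix $-ic(A)$ anticommutes with $\hat c(Y)$, so $A$ does not contribute to this term. Moreover,
\[
\cD_0\,\hat c(Y)+\hat c(Y)\cD_0=\sum_{j,k}S_{jk}c_j\hat c_k=\sum_{j,k}S_{jk}(\ee_j\ii_k-\ii_j\ee_k)=2\widehat S-\tr S ,
\]
where we used the symmetry of $S$. Integration by parts gives the result.
\end{proof}

Until the end of Section \ref{s:nec}, we take $w=1$ and $S=\nabla^2f$. By \eqref{e:riccati}, the identity becomes
\begin{equation}\label{e:identity}
\|Q_A\Psi\|^2=\|\cD_A\Psi\|^2+\int(V-E_0)|\Psi|^2+2\int\langle\widehat S\Psi,\Psi\rangle,\qquad\Psi\in H^1_c .
\end{equation}
Suppose that $f$ is $2$-convex. By \eqref{e:Spos}, the last term is nonnegative on even forms. Together with \eqref{e:gap}, this gives the bound
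\begin{equation}\label{e:lower}
\|Q_A\Psi\|\geq\kappa\|\Psi\|\quad\text{for all even }\Psi\in H^1_c\text{ vanishing on }B_{R_0},
\end{equation}
whatever the admissible potential $A$ is. We will deduce from it the following existence result.

\begin{prop}\label{p:zero}
Suppose that $V$ satisfies \eqref{e:gap} and that $f$ is $2$-convex. Then, for every admissible $A$, there is a nonzero even form $\Psi\in L^2\cap H^1_{\loc}$ with $Q_A\Psi=0$.
\end{prop}

Its proof occupies Sections \ref{s:domain}--\ref{s:limit}. Before that, we show how it yields the inequality.

\subsection{Proof of (iii)$\Rightarrow$(i) and of strictness}
Let $f$ be $2$-convex, and suppose that $E(A,V)\geq E_0$. Take $\Psi$ from Proposition \ref{p:zero}. Applying \eqref{e:identity} to $\chi_R\Psi$ and using \eqref{e:comm}, we get
\[
\big(E(A,V)-E_0\big)\|\chi_R\Psi\|^2+2\int\chi_R^2\langle\widehat S\Psi,\Psi\rangle\leq\|Q_A(\chi_R\Psi)\|^2\leq CR^{-2}\|\Psi\|^2 .
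\]
Both terms on the left are nonnegative. Letting $R\to\infty$, we find that $E(A,V)=E_0$ and that $\langle\widehat S\Psi,\Psi\rangle=0$ almost everywhere. This proves (i).

If $f$ is strictly $2$-convex, it follows further that $\Psi$ has degree zero. Write $\Psi=\varphi u$ with $u\in H^1_{\loc}$. The equation $Q_A\Psi=0$ then reads $du=iuA$. Hence $|u|$ is a nonzero constant, and
\[
i|u|^2dA=d(\bar u\,du)=d\bar u\wedge du=|u|^2A\wedge A=0 .
\]
So $E(A,V)\geq E_0$ is possible only if $dA=0$. \qed

\subsection{The domain}\label{s:domain}
Let $\Dom Q_A$ be the space of all $\Psi\in L^2(\RR^n,\Lambda)$ such that the distribution $Q_A\Psi$ belongs to $L^2$.

\begin{lemma}\label{l:domain}
We have $\Dom Q_A\subset H^1_{\loc}$, and
\begin{equation}\label{e:elliptic}
\|\Psi\|_{H^1(B_r)}\leq C_r\big(\|Q_A\Psi\|+\|\Psi\|\big),\qquad\Psi\in\Dom Q_A ,
\end{equation}
where $C_r$ depends only on $r$, $f$ and the restriction of $A$ to $B_{r+1}$. For $\Psi\in\Dom Q_A$, the forms $\chi_R\Psi$ converge to $\Psi$ in the graph norm. The operator $Q_A$ is self-adjoint on this domain, with core $C_c^\infty$.
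\end{lemma}

\begin{proof}
Write $Q_A=\cD_0+M$, where $M$ is a Hermitian matrix function in $L^p_{\loc}$ for some $p>n$. The perturbation $1_{B_{r+1}}M$ is compact from $H^1$ to $L^2$. Therefore $\cD_0+1_{B_{r+1}}M$ is self-adjoint on $H^1$, its graph norm is equivalent to the $H^1$ norm, and $C_c^\infty$ is a core for it. Take $\zeta\in C_c^\infty(B_{r+1})$ equal to $1$ on $B_r$. If $\Psi\in\Dom Q_A$, then $\zeta\Psi$ lies in the domain of the adjoint of this operator, which is $H^1$. This gives the inclusion and \eqref{e:elliptic}.

The convergence of $\chi_R\Psi$ follows from \eqref{e:comm}, and so $C_c^\infty$ is a core for $Q_A$. By definition, $Q_A$ is the adjoint of its restriction to $C_c^\infty$. Hence it is self-adjoint.
\end{proof}

Let $T_A$ be the restriction of $Q_A$ to even forms, considered as an operator into odd forms. Its adjoint is the restriction of $Q_A$ to odd forms. From now until the end of this section, $f$ is $2$-convex. By Lemma \ref{l:domain}, the bound \eqref{e:lower} holds for all $\Psi\in\Dom T_A$ vanishing on $B_{R_0}$. Using \eqref{e:comm}, we obtain
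\begin{equation}\label{e:basic}
\kappa\|g\Psi\|\leq\|gT_A\Psi\|+\big\||\nabla g|\Psi\big\|,\qquad\Psi\in\Dom T_A,
\end{equation}
for every bounded real Lipschitz function $g$ that vanishes on $B_{R_0}$. We put
\[
\eta(x)=\min\big(1,(|x|-R_0)_+\big).
\]

\subsection{The index}
For $u\in H^1_c$ with values in $\CC$, $\CC^N$ or $\Lambda$, let
\[
h(u)=\int\big(|\nabla u|^2+(V-E_0)|u|^2\big)=\int\varphi^2|\nabla(u/\varphi)|^2 .
\]
The second equality is \eqref{e:identity} with $A=0$ in degree zero, applied to each component. Since $\|\cD_0\Psi\|=\|\nabla\Psi\|$, we have in all degrees
\begin{equation}\label{e:identity0}
\|Q_0\Psi\|^2=h(\Psi)+2(\widehat S\Psi,\Psi),\qquad\Psi\in H^1_c .
\end{equation}

\begin{lemma}\label{l:index}
If $A$ is admissible and compactly supported, then $\ker T_A\neq0$.
\end{lemma}

\begin{proof}
Estimate \eqref{e:basic} with $g=\eta$ gives
\[
\|\Psi\|\leq C\big(\|T_0\Psi\|+\|\Psi\|_{L^2(B_{R_0+1})}\big),\qquad \Psi\in\Dom T_0 .
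\]
By \eqref{e:elliptic}, restriction to $B_{R_0+1}$ is compact from $\Dom T_0$ to $L^2$. It follows that $T_0$ has a finite-dimensional kernel and a closed range.

We claim that $T_0$ is onto. Let $\Phi\in L^2$ be an odd form with $Q_0\Phi=0$, and let $\Phi_k$ be its component of degree $k$. The right hand side of \eqref{e:identity0} does not mix degrees. Therefore
\begin{equation}\label{e:degrees}
\sum_k\|Q_0(\chi_R\Phi_k)\|^2=\|Q_0(\chi_R\Phi)\|^2\to0,\qquad R\to\infty .
\end{equation}
In particular, $Q_0\Phi_k=0$. Since $d_f\Phi_k$ and $d_f^*\Phi_k$ have different degrees, both vanish.

Let $k\geq3$. By \eqref{e:Spos}, \eqref{e:identity0} and \eqref{e:degrees}, $h(\chi_R\Phi_k)\to0$. Thus $\Phi_k=\varphi\omega$ with a constant $\omega\in\Lambda^k$, and the equation $d_f^*\Phi_k=0$ becomes $\ii(\nabla\varphi)\omega=0$. If $\omega\neq0$, the vectors $v$ with $\ii(v)\omega=0$ form a proper subspace of $\RR^n$. Then $\varphi$ is constant in some direction, which is impossible for a positive function in $L^2$. So $\Phi_k=0$.

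Let $k=1$. As $Q_0$ has real coefficients, we may assume that $\Phi_1$ is real. The form $\Phi_1/\varphi$ is closed, so $\Phi_1=\varphi\,dg$ with a real $g\in H^1_{\loc}$. The equation $d_f^*\Phi_1=0$ says that $\Div(\varphi^2\nabla g)=0$. Testing it against $\chi_Rg_m$, where $g_m=\max(-m,\min(g,m))$, we get
\[
\int\chi_R\,\varphi^2|\nabla g_m|^2=-\int\varphi^2g_m\nabla g\cdot\nabla\chi_R\leq CmR^{-1}\|\varphi\|\,\|\Phi_1\| .
\]
Letting $R\to\infty$, we see that $\nabla g_m=0$ for every $m$. So $\Phi_1=0$, and the claim is proved.

Since $\varphi\in\ker T_0$, the operator $T_0$ is Fredholm with positive index. For compactly supported $A$, Lemma \ref{l:domain} shows that $\Dom T_A=\Dom T_0$ and that $T_A-T_0=-ic(A)$ is compact from this space to $L^2$. A compact perturbation preserves the Fredholm property and the index \cite[Theorem IV.5.26]{Kato}. Hence $T_A$ has positive index too.
\end{proof}

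\subsection{Localization of zero modes}

\begin{lemma}\label{l:decay}
There is a constant $C$, depending only on $\kappa$ and $R_0$, such that for every admissible $A$ and every $\Psi\in\ker T_A$,
\[
\int e^{\kappa|x|}|\Psi(x)|^2dx\leq C\|\Psi\|^2 .
\]
\end{lemma}

\begin{proof}
We use \eqref{e:basic} with $g=\eta\,e^{\kappa\min(|x|,m)/2}$. Since
\[
|\nabla g|\leq\frac\kappa2\,g+e^{\kappa(R_0+1)/2},
\]
we get $\frac\kappa2\|g\Psi\|\leq e^{\kappa(R_0+1)/2}\|\Psi\|$. It remains to let $m\to\infty$ and to add the integral over $B_{R_0+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:zero}}\label{s:limit}
Put $A^{(m)}=1_{B_m}A$. By Lemma \ref{l:index}, there is $\Psi^{(m)}\in\ker T_{A^{(m)}}$ with $\|\Psi^{(m)}\|=1$. For each $r$, estimate \eqref{e:elliptic} shows that the forms $\Psi^{(m)}$, $m\geq r+1$, are bounded in $H^1(B_r)$. By Lemma \ref{l:decay}, their $L^2$ norms outside $B_r$ tend to zero as $r\to\infty$, uniformly in $m$. Therefore a subsequence converges in $L^2$ to an even form $\Psi$ of norm one.

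For any $\Theta\in C_c^\infty$, we have $(\Psi^{(m)},Q_A\Theta)=0$ as soon as $B_m$ contains the support of $\Theta$. Hence $Q_A\Psi=0$, and $\Psi\in H^1_{\loc}$ by Lemma \ref{l:domain}. \qed

\section{Necessity of $2$-convexity}\label{s:nec}

The implication (i)$\Rightarrow$(ii) is trivial. To finish the proof of Theorem \ref{t:main}, we assume that $f$ is not $2$-convex and construct a weak field that raises the energy.

\subsection{Test fields}
There is an orthonormal pair of vectors over which the trace of $S=\nabla^2f$ is negative on a set of positive measure. Otherwise, a countable dense family of pairs would show that $f$ is $2$-convex. After a rotation, we may therefore assume that $S_{11}+S_{22}<0$ on a set of positive measure.

With a real function $g\in C_c^\infty(\RR^n)$, we associate the two-form
\[
G=\varphi\,dg\wedge dx_2\in H^1_c
\]
and the number $s=(\widehat SG,G)$. The form $\widehat SG$ is compactly supported and belongs to $L^q$, hence to $H^{-1}$.

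\begin{lemma}\label{l:test}
For every $C_0>0$, one can choose $g$ so that
\[
\int\varphi\,\widehat SG\,dx=0,\qquad s<0,\qquad C_0\|\widehat SG\|^2_{H^{-1}}\leq|s| .
\]
\end{lemma}

We postpone the proof to Section \ref{s:test}. The form $G$ determines a magnetic potential
\[
A=\varphi^{-1}d_f^*G=\big(d^*+2\ii(\nabla f)\big)(dg\wedge dx_2).
\]
It is real, has compact support and belongs to $W^{1,q}$, so it is admissible. Since $\varphi^2A=d^*(\varphi G)$, we have
\begin{equation}\label{e:gauge}
\Div(\varphi^2A)=0 .
\end{equation}
Moreover, $d_fG=0$, so that $Q_0G=\varphi A$. For a test two-form $\Theta$, this gives $(Q_0\Theta,Q_0G)=(\Theta,\varphi\,dA)$. Identity \eqref{e:identity0}, which does not require $2$-convexity, and its polarization now yield
\begin{equation}\label{e:AG}
\|\varphi A\|^2=h(G)+2s,\qquad \varphi\,dA=(H-E_0)G+2\widehat SG .
\end{equation}
The second equation holds componentwise in the sense of distributions.

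For a real two-form $\omega$, let $\Sigma(\omega)=-i\sum_{j<k}\omega_{jk}\gamma_j\gamma_k$. This is a Hermitian matrix, and the Clifford relations imply that
\begin{equation}\label{e:Sigma}
\Sigma(\omega)\Sigma(\omega')+\Sigma(\omega')\Sigma(\omega)=2\langle\omega,\omega'\rangle\quad\text{if}\quad\omega\wedge\omega'=0 .
\end{equation}
The forms $G$ and $\partial_jG$ are of the type $\theta\wedge dx_2$, so their wedge squares vanish. Also $G\wedge\widehat SG=0$, because
\[
\widehat S(\theta\wedge dx_2)=(S\theta)\wedge dx_2+\theta\wedge(S\,dx_2).
\]
For $z\in\CC^N$, put $F=\Sigma(G)z$ and $K=\Sigma(\widehat SG)z$. By \eqref{e:Sigma} and the triangle inequality,
\begin{equation}\label{e:FK}
h(F)=h(G)|z|^2,\qquad\re(F,K)=s|z|^2,\qquad\|K\|_{H^{-1}}\leq n\|\widehat SG\|_{H^{-1}}|z| .
\end{equation}

\subsection{Proof of (ii)$\Rightarrow$(iii)}
We extend $h$ to the form domain of $H$ and use the same letter for the associated sesquilinear form. The eigenvalue $E_0$ is simple and isolated, and the negative part of $V$ is infinitesimally form bounded. Hence there is $c_0>0$ such that
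\begin{equation}\label{e:coercive}
h(v)\geq c_0\|v\|_{H^1}^2
\end{equation}
whenever all components of $v$ are orthogonal to $\varphi$. Choose $g$ by Lemma \ref{l:test} with $C_0=8n^2/c_0$. Then all components of $K$ are orthogonal to $\varphi$.

Let $\gamma(A)=\sum_j A_j\gamma_j$ and
\[
b(u,u')=(D_0u,\gamma(A)u')+(\gamma(A)u,D_0u').
\]
This is a bounded Hermitian form on $H^1$. For $\varepsilon>0$ and $u\in C_c^\infty(\RR^n,\CC^N)$,
\[
\mathcal E_\varepsilon(u):=\|D_{\varepsilon A}u\|^2+\int(V-E_0)|u|^2=h(u)-\varepsilon b(u,u)+\varepsilon^2\big\||A|u\big\|^2 .
\]
A direct computation gives
\[
D_0\gamma(A)+\gamma(A)D_0=-i(\Div A+2A\cdot\nabla)+\Sigma(dA).
\]
By \eqref{e:gauge}, the first term on the right annihilates $\varphi$. In view of \eqref{e:AG}, we obtain
\begin{equation}\label{e:b}
b(v,\varphi z)=h(v,F)+2(v,K)
\end{equation}
for $v\in C_c^\infty$, and then by density for all $v$ in the form domain. In particular, $b(\varphi z,\varphi z)=0$.

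Decompose $u=\varphi z+v$, where $z\in\CC^N$ and the components of $v$ are orthogonal to $\varphi$. Then $h(u)=h(v)$. By \eqref{e:coercive},
\[
|b(v,v)|\leq Ch(v),\qquad\big\||A|u\big\|^2\geq\|\varphi A\|^2|z|^2-C|z|h(v)^{1/2}.
\]
Combining these estimates with \eqref{e:b} and \eqref{e:AG}, we get
\begin{equation}\label{e:Eeps}
\mathcal E_\varepsilon(u)\geq\mathcal M-C\varepsilon\big(h(v)+\varepsilon^2|z|^2\big),
\end{equation}
where
\[
\mathcal M=h(v)-2\varepsilon\re h(v,F)-4\varepsilon\re(v,K)+\varepsilon^2\big(h(G)+2s\big)|z|^2 .
\]

To complete the square, put $v'=v-\varepsilon F^\perp$, where $F^\perp$ is obtained from $F$ by projecting each component onto the orthogonal complement of $\varphi$. Replacing $F$ by $F^\perp$ does not change $h(\cdot,F)$ or $(F,K)$. Thus \eqref{e:FK} gives
\[
\mathcal M=h(v')-4\varepsilon\re(v',K)-2s\varepsilon^2|z|^2 .
\]
By \eqref{e:coercive}, \eqref{e:FK} and the choice of $C_0$,
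\[
4\varepsilon|(v',K)|\leq\frac12h(v')+\frac{8\varepsilon^2}{c_0}\|K\|^2_{H^{-1}}\leq\frac12h(v')+|s|\varepsilon^2|z|^2 .
\]
Since $s<0$ and $h(v)\leq2h(v')+2\varepsilon^2h(G)|z|^2$, we conclude that
\[
\mathcal M\geq\frac12h(v')+|s|\varepsilon^2|z|^2\geq c_1\big(h(v)+\varepsilon^2|z|^2\big)
\]
with $c_1>0$ independent of $\varepsilon$ and $u$. For small $\varepsilon$, \eqref{e:Eeps} and \eqref{e:coercive} now imply that $\mathcal E_\varepsilon(u)\geq c_2\varepsilon^2\|u\|^2$ with $c_2>0$. In other words, $E(\varepsilon A,V)>E_0$.

Finally, fix such an $\varepsilon$ and mollify $\varepsilon A$. The mollifications converge in $L^p$ for some $p>n$ and are supported in a fixed ball. So they change $\mathcal E_\varepsilon(u)$ by at most an arbitrarily small multiple of $\|u\|^2_{H^1}$. Since $\|u\|^2_{H^1}\leq C(\mathcal E_\varepsilon(u)+\|u\|^2)$, the strict inequality persists for a smooth compactly supported potential. This contradicts (ii). \qed

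\subsection{Proof of Lemma \ref{l:test}}\label{s:test}
Choose a real $\zeta\in C_c^\infty$ with
\[
\int\zeta^2\varphi^2(S_{11}+S_{22})<0,
\]
and let $g_m=m^{-1}\zeta\sin(mx_1)$. The corresponding two-forms have supports in a fixed compact set and satisfy, uniformly in $x$,
\[
G_m=\varphi\zeta\cos(mx_1)\,dx_1\wedge dx_2+O(m^{-1}).
\]
By the Riemann--Lebesgue lemma,
\[
(\widehat SG_m,G_m)\to\frac12\int\zeta^2\varphi^2(S_{11}+S_{22})<0 ,
\]
and $\widehat SG_m\to0$ weakly in $L^q$. As $q>n/2$, the space $L^q$ on a bounded set embeds compactly into $H^{-1}$. Hence $\|\widehat SG_m\|_{H^{-1}}\to0$.

The map $\ell(g)=\int\varphi\,\widehat SG\,dx$ is linear and has a finite-dimensional range, and $\ell(g_m)\to0$. Let $\rho$ be a linear right inverse of $\ell$, defined on this range. The functions $\rho(\ell(g_m))$ tend to zero in a fixed finite-dimensional subspace of $C_c^\infty$. Subtracting them from $g_m$ gives $\ell=0$ and does not affect the limits above. Any sufficiently large $m$ then provides the required function. \qed

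\section{Examples}\label{s:examples}

We now derive Corollary \ref{c:examples} from Theorem \ref{t:main}.

(a) Here $E_0=-Z^2/4$, so \eqref{e:gap} holds, and $f=Z|x|/2$ up to a constant. The eigenvalues of $\nabla^2f$ are $0$, $Z/(2|x|)$ and $Z/(2|x|)$. Thus $f$ is strictly $2$-convex. If $dA=0$, then $A=d\theta$ with $\theta\in W^{1,p}_{\loc}$. Multiplication by $e^{i\theta}$ preserves $H^1_c$ and shows that $E(A,V)=E_0$.

(b) By the theorem of Brascamp and Lieb \cite[Theorem 6.1]{BL76}, the ground state of $-\Delta+V$ is log-concave if $V$ is convex and tends to $+\infty$ at infinity. So $f$ is convex.

(c) Extend $A$ by zero and apply (b) to $V_m=m\dist(\cdot,\Omega)$. Since $E(0,V_m)\leq\lambda_1(\Omega)$, there are $u_m\in C_c^\infty$ of norm one with
\[
\|D_Au_m\|^2+m\int\dist(x,\Omega)|u_m|^2dx\leq\lambda_1(\Omega)+\frac1m .
\]
The sequence is bounded in $H^1$, and its mass outside any neighborhood of $\overline\Omega$ tends to zero. A subsequence therefore converges, weakly in $H^1$ and strongly in $L^2$, to some $u$ of norm one that vanishes outside $\overline\Omega$. As $\Omega$ is a Lipschitz domain, $u\in H^1_0(\Omega)$. By lower semicontinuity, $\|D_Au\|^2\leq\lambda_1(\Omega)$, and (c) follows by density.

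(d) The ground state is even, and it is $C^1$ near the origin. Hence $\nabla f(0)=0$. By \eqref{e:riccati}, $\Delta f=|\nabla f|^2+E_0-V<0$ almost everywhere near the origin, so $f$ is not $2$-convex. For the two-center potential, the ground state of one atom is a trial function showing that $E_0<-1/4$. On the other hand, $V(0)=-2/|a|\geq-1/4$ if $|a|\geq8$. \qed

\medskip
It remains to justify the remark on the essential spectrum made in the introduction. The proof of Lemma \ref{l:domain} shows that $D_A$ is essentially self-adjoint on $C_c^\infty$. Apply (b) to $V=t^2|x-x_t|^2$, where $t>0$ and $|x_t|=1/t$. Then $E_0=nt$, and we obtain $u_t\in C_c^\infty$ of norm one with
\[
\|D_Au_t\|^2+t^2\int|x-x_t|^2|u_t|^2dx\leq(n+1)t .
\]
As $t\to0$, we have $\|D_Au_t\|\to0$, and the mass of $u_t$ in each fixed ball tends to zero. By Weyl's criterion, $0\in\sigma_{\rm ess}(D_A)$.

\section{The relativistic atom}\label{s:dirac}

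In this section we prove Theorem \ref{t:dirac}. The equation $Q_A\Psi=0$ does not involve the weight $w$ of Lemma \ref{l:identity}. We can therefore take a zero mode from Proposition \ref{p:zero} and insert it into the weighted identity.

\subsection{The deformation}
Put
\[
\mu=\sqrt{1-\nu^2},\qquad a=\frac{1-\mu}{\nu},
\]
so that $(1+\mu)a=\nu$ and $(1+\mu)a^2=1-\mu$. Fix $\lambda>\mu$. For $\delta>0$ and $r=|x|$, define
\[
y(r)=\frac{a\,r^\mu}{r^\mu+\delta^\mu},\qquad w=\frac1{1+\lambda+\nu/r},\qquad f(x)=\int_0^{|x|}y(t)\Big(1+\lambda+\frac\nu t\Big)dt .
\]
Then $Y=w\nabla f=y(r)x/r$. The Jacobian matrix $S$ of $Y$ is symmetric, and its eigenvalues $y'$, $y/r$, $y/r$ are nonnegative. Near the origin, $|S|=O(r^{\mu-1})$, $|\nabla f|=O(r^{\mu-1})$ and $|\nabla^2f|=O(r^{\mu-2})$. Hence $f\in W^{2,q}_{\loc}$ and $Y\in W^{1,q}_{\loc}$ for $3/2<q<3/(2-\mu)$.

The auxiliary potential $V_f=|\nabla f|^2-\Delta f$ belongs to $L^q_{\loc}$ and tends to $(1+\lambda)^2a^2>0$ at infinity. The positive function $e^{-f}\in H^1$ solves $(-\Delta+V_f)e^{-f}=0$. So it is the ground state of $-\Delta+V_f$ up to normalization, the ground state energy is zero, and $V_f$ satisfies \eqref{e:gap}. The eigenvalues of $\nabla^2f$ are $f''$, $f'/r$, $f'/r$. Since $f'\geq0$ and the function $rf'=y\,((1+\lambda)r+\nu)$ is increasing, $f$ is $2$-convex. Thus Proposition \ref{p:zero} applies to $f$.

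\begin{lemma}\label{l:super}
If $\delta$ is sufficiently small, then
\[
w|\nabla f|^2-\Div Y\geq1-\lambda-\frac\nu r,\qquad r>0 .
\]
\end{lemma}

\begin{proof}
The difference of the two sides is
\[
U=(1+\lambda)y^2-(1-\lambda)+\frac{\nu y^2-2y+\nu-ry'}{r}.
\]
Since $0\leq y\leq a$, we have
\[
\nu y^2-2y+\nu=(a-y)(1+\mu-\nu y)\geq2\mu(a-y),\qquad ry'=\frac{\mu y(a-y)}{a}\leq\mu(a-y),
\]
and
\[
(1+\lambda)y^2-(1-\lambda)\geq\lambda-\mu-(1+\mu)(a^2-y^2)\geq\lambda-\mu-2\nu(a-y).
\]
It follows that
\[
U\geq\lambda-\mu+(a-y)\Big(\frac\mu r-2\nu\Big).
\]
For $r\leq\mu/(2\nu)$ the right hand side is positive. For $r\geq\mu/(2\nu)$ we have $a-y\leq a(2\nu\delta/\mu)^\mu$, so it is positive as well when $\delta$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{t:dirac}}
Fix $\delta$ as in Lemma \ref{l:super}, and let $\Psi$ be the even zero mode of $Q_A$ given by Proposition \ref{p:zero}. We use the form $J^A_\lambda$ for $\Lambda$-valued functions, with $\cD_A$ in place of $D_A$. By Lemma \ref{l:identity}, Lemma \ref{l:super} and the inequality $\widehat S\geq0$,
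\[
J_\lambda^A(\chi_R\Psi)\leq\int w|Q_A(\chi_R\Psi)|^2\leq CR^{-2}\|\Psi\|^2 .
\]
Therefore, for any $\lambda'>\lambda$ and all sufficiently large $R$,
\[
J^A_{\lambda'}(\chi_R\Psi)\leq J_\lambda^A(\chi_R\Psi)-(\lambda'-\lambda)\|\chi_R\Psi\|^2<0 .
\]
The space $\Lambda$ is an orthogonal sum of copies of $\CC^2$, on each of which $(ic_j)$ acts as $(\sigma_j)$ or as $(-\sigma_j)$. Accordingly, the form $J^A_{\lambda'}$ splits into a sum of copies of the original form. One of the $\CC^2$-valued components of $\chi_R\Psi$ must give it a negative value. By density, so does some $u\in C_c^\infty(\RR^3,\CC^2)$. Thus $\lambda_\nu(A)\leq\lambda'$. Since $\lambda'>\lambda>\mu$ were arbitrary, $\lambda_\nu(A)\leq\mu$. \qed

\end{document}
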